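\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{times}

\title{On partition ordinals and epsilon numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\ufootnote#1{\let\savedthfn\thefootnote\let\thefootnote\relax
\footnote{#1}\let\thefootnote\savedthfn\addtocounter{footnote}{-1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\maketitle

\ufootnote{{\it 2020 Mathematics Subject Classification.}~Primary: 03E02, Secondary: 05D10, 05C55}

\ufootnote{{\it Keywords and phrases.}~clique, countable ordinal, epsilon number, graph, oscillation, partition relation, Ramsey, tree}

\noindent{\bf Abstract.} We determine the infinite countable ordinals $\alpha$ satisfying $\alpha\to(\alpha,m)^2$ for every natural number $m$. They are $\omega$, $\omega^2$, $\omega^\omega$, and the epsilon numbers. In particular, the theorems of Specker and Chang-Milner extend to uncountably many countable ordinals. We also show that there is a natural number $m_0$ such that, for countable ordinals, the relation for $m_0$ implies the relation for every $m$. For an epsilon number, the infinite homogeneous set can be chosen closed, so that there are countable topological partition ordinals above $\omega$. Both halves of the classification come from a study of the oscillation between two branches of a tree.

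\section{Introduction}

We consider a classical problem in the partition calculus of countable ordinals. A set of vertices of a graph is a {\bf clique} if any two of its points are adjacent, and is {\bf independent} if no two of its points are adjacent. If $\alpha,\beta$ are ordinals and $m\in\omega$, then
$$\alpha\to(\beta,m)^2$$
means that any graph on $\alpha$ has an independent set of order type $\beta$ or a clique of size $m$. We write $\to_{\rm top}$ if the independent set is instead required to be homeomorphic to $\beta$. An ordinal with $\alpha\to(\alpha,3)^2$ is a {\bf partition ordinal}. Erd\H os asked for a description of the countable partition ordinals, and whether they satisfy $\alpha\to(\alpha,m)^2$ for every $m$ (see [E], and Section 9 in [H-La] for a survey).

\medskip

Three infinite countable ordinals are known to satisfy this relation for every $m$: $\omega$ by Ramsey's theorem, $\omega^2$ by [Sp], and $\omega^\omega$ by the work of Chang and Milner (see [C], [La1]). Galvin and Larson proved that a countable partition ordinal above $\omega^2$ has the form $\omega^{\omega^\gamma}$ (see [G-La]). Recall that a nonzero ordinal is {\bf indecomposable} if it is not the sum of two smaller ordinals. For $2\leq\gamma<\omega_1$, the following is known about $\alpha=\omega^{\omega^\gamma}$.

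\medskip

\noindent - If the Cantor normal form of $\gamma$ is a sum of one or two indecomposable ordinals, then $\alpha$ is a partition ordinal. With four or more summands, it is not (see [Sc]).

\smallskip

\noindent - If $\gamma$ is decomposable, then $\alpha\not\to(\alpha,6)^2$ (see [D], [Sc], and the improvement in [La2]). So the second question of Erd\H os has a negative answer.

\smallskip

\noindent - If $\gamma$ has the form $\omega^{\delta+1}$, then the relation fails for some large $m$, by a result of Darby (see [H-La]).

\medskip

These results do not say which countable ordinals satisfy the relation for every $m$. To our knowledge, no example above $\omega^\omega$ was known. Our main result solves this problem. Recall that $\varepsilon$ is an {\bf epsilon number} if $\omega^\varepsilon=\varepsilon$.

\begin{thm}\label{main} There is a natural number $m_0$ such that the following are equivalent for any infinite countable ordinal $\alpha$:

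\smallskip

(a) $\alpha\to(\alpha,m)^2$ for each $m\in\omega$,

\smallskip

(b) $\alpha\to(\alpha,m_0)^2$,

\smallskip

(c) $\alpha\in\{\omega,\omega^2,\omega^\omega\}$, or $\alpha$ is an epsilon number.
\end{thm}

Thus, among countable ordinals, the implication proposed by Erd\H os becomes true once $3$ is replaced with $m_0$. The positive half of Theorem \ref{main} holds in a topological form.

\begin{thm}\label{pos} Let $\varepsilon$ be a countable epsilon number, and $m\in\omega$. Then any graph on $\varepsilon$ has a closed independent set of order type $\varepsilon$ or a clique of size $m$. In particular, $\varepsilon\to_{\rm top}(\varepsilon,m)^2$.\end{thm}

This answers the question, raised in [Ca-Hi], whether some countable $\alpha>\omega$ satisfies $\alpha\to_{\rm top}(\alpha,3)^2$. The negative half uses the same concrete graph for all the remaining ordinals.

\begin{thm}\label{neg} There is a natural number $m_0\geq 3$ such that $\omega^{\omega^\gamma}\not\to(\omega^{\omega^\gamma},m_0)^2$ for each countable ordinal $\gamma$ with $2\leq\gamma<\omega^\gamma$.\end{thm}

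The method has features in common with Section 3.2 in [L], where Lecomte strengthens Baumgartner's theorem [B] on colorings of pairs of rationals. He uses a variant of the oscillation map of [T], computed by removing the last blocks of two finite sequences. It is preserved when a tree is copied node by node, each new node being placed beyond all the previous ones. Any prescribed oscillation can then be produced by extending two branches in turn.

We study oscillation in well-founded trees, and record the nodes at which the two branches alternate. Node-by-node copies preserve this record. They also allow us to make a graph independent of the last entry of the record, at the cost of one exponential in the rank. An epsilon number can pay this cost any finite number of times. This is enough to build a clique, by producing its edges one after the other. In the remaining cases, the last entries carry information that no copy can erase, and this leads to Theorem \ref{neg}.

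Several ingredients have earlier sources. Interleaving patterns are the basic tool in [La1], [D] and [Sc]. The clique in Lemma \ref{short} is the one in [La1], and our graph in Section 4 is in the spirit of the colorings in [D] and [Sc]. Lemma \ref{stab} is a version of the Erd\H os-Rado end-homogeneity argument, with an ordinal loss familiar from [K-So].

\medskip

\noindent{\bf Questions.} Our number $m_0$ is very large. What is its least possible value? The case $m=3$ of the problem of Erd\H os, when $\gamma$ has exactly three summands, is not settled here.

\medskip

Section 2 introduces the trees. We prove Theorem \ref{pos} in Section 3, and Theorems \ref{neg} and \ref{main} in Section 4.

\section{Trees and oscillation}

\subsection{Preliminary results}

\noindent{\bf Notation.} A {\bf tree} is a set $T\subseteq\omega$ with a partial order $\sqsubseteq$ such that $0$ is the least element, the predecessors of any node form a chain, there is no infinite chain, and $s\sqsubseteq t$ implies $s\leq t$. Between nodes, $<$ always denotes the order of the natural numbers. We set $N_s:=\{t\in T\mid s\sqsubseteq t\}$. The {\bf children} of $s$ are its immediate successors. We say that $t$ is an {\bf $n$-extension} of $s$ if $t\in N_c$ for some child $c>n$ of $s$.

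Let $X\subseteq T$ and $s\in T$. By well-founded recursion, $\rho_X(s)$ is the least ordinal $\xi$ for which there is $n$ such that $\rho_X(t)<\xi$ for each $n$-extension $t\in X$ of $s$. We will constantly use the following reformulation:
$$\rho_X(s)>\xi\Leftrightarrow\mbox{for each }n\mbox{, }s\mbox{ has an }n\mbox{-extension }t\in X\mbox{ with }\rho_X(t)\geq\xi.$$
We set $X^\xi:=\{t\in X\mid\rho_X(t)\geq\xi\}$. The natural (Hessenberg) sum of ordinals is denoted by $\oplus$. It is strictly increasing in each variable, and the ordinals below $\omega^\beta$ are closed under $\oplus$. The next lemma lists standard properties of this Cantor-Bendixson rank.

\begin{lem}\label{rank} Let $T$ be a tree, $s\in T$, and $X,Y\subseteq T$.

\smallskip

(a) If, for some $n$, each $n$-extension of $s$ in $X$ is in $Y$, then $\rho_X(s)\leq\rho_Y(s)$.

\smallskip

(b) $\rho_{X\cup Y}(s)\leq\rho_X(s)\oplus\rho_Y(s)$.

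\smallskip

(c) If $\rho_X(s)\geq\xi+\beta$, then $\rho_{X^\xi}(s)\geq\beta$.
\end{lem}

\pf (a) We use well-founded induction. If $t$ is an $n$-extension of $s$, then $X\cap N_t\subseteq Y$, so that $\rho_X(t)\leq\rho_Y(t)$. The result follows.

\smallskip

\noindent (b) Choose $n$ witnessing the definitions of both $\rho_X(s)$ and $\rho_Y(s)$, and let $t$ be an $n$-extension of $s$. Each point of $N_t$ is an $n$-extension of $s$, so that $\rho_X(t)\leq\rho_X(s)$ and $\rho_Y(t)\leq\rho_Y(s)$. If $t\in X\cup Y$, then one of these inequalities is strict. By induction, $\rho_{X\cup Y}(t)<\rho_X(s)\oplus\rho_Y(s)$.

\smallskip

\noindent (c) We use induction on $\beta$. If $\beta'<\beta$ and $n\in\omega$, then $s$ has an $n$-extension $t\in X$ with $\rho_X(t)\geq\xi+\beta'$. Then $t\in X^\xi$ and $\rho_{X^\xi}(t)\geq\beta'$. Thus $\rho_{X^\xi}(s)>\beta'$.\qed

\noindent{\bf Notation.} Let $\theta\geq 1$ be a countable ordinal. We fix a tree $T_\theta$ and a labeling $r\colon T_\theta\to\theta+1$ such that $r(0)=\theta$, the children of any node $s$ have labels below $r(s)$, and each ordinal below $r(s)$ labels infinitely many of them.

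We equip $T_\theta$ with the Kleene-Brouwer order. In this order, $N_s$ is an interval consisting of the intervals $N_c$, for the children $c$ of $s$ in increasing order, followed by $s$. By induction, $N_s\setminus\{s\}$ has order type $\omega^{r(s)}$ if $r(s)>0$. So we can identify $T_\theta\setminus\{0\}$ with the ordinal $\omega^\theta$. Order types and closed sets refer to this identification.

\begin{lem}\label{type} Let $X\subseteq T_\theta\setminus\{0\}$.

\smallskip

(a) If $X$ has order type $\omega^\theta$ and $Y:=\{s\mid X\cap N_s\neq\emptyset\}$, then $\rho_Y(0)\geq\theta$.

\smallskip

(b) If $t\in X$ and $\rho_X(t)\geq\beta>0$, then $X\cap N_t$ contains a closed set of order type $\omega^\beta+1$.
\end{lem}

\pf (a) We show, by induction on $\beta$, that if $t$ is $\sqsubseteq$-maximal among the nodes for which $X\cap N_t$ has type at least $\omega^\beta$, then $\rho_Y(t)\geq\beta$. Let $\beta'<\beta$. The types of the sets $X\cap N_c$, for the children $c$ of $t$, are below $\omega^\beta$ and have sum at least $\omega^\beta$. An $\omega$-sum of ordinals below $\omega^{\beta'}$ is at most $\omega^{\beta'}$, so infinitely many of these types are at least $\omega^{\beta'}$. By the induction hypothesis, each of the corresponding sets $N_c$ contains $t'\in Y$ with $\rho_Y(t')\geq\beta'$. Thus $\rho_Y(t)>\beta'$. It remains to take $t=0$ and $\beta=\theta$.

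\smallskip

\noindent (b) Let $(\beta_n)$ list the ordinals below $\beta$, each infinitely often. Choose children $c_0<c_1<\cdots$ of $t$, and $t_n\in X\cap N_{c_n}$ with $\rho_X(t_n)\geq\beta_n$. Set $K_n:=\{t_n\}$ if $\beta_n=0$. Otherwise the induction hypothesis gives a closed set $K_n\subseteq X\cap N_{t_n}$ of type $\omega^{\beta_n}+1$. The set $\{t\}\cup\bigcup_nK_n$ is as desired.\qed

\subsection{Positions and block subtrees}

\noindent{\bf Notation.} If $x\in T\setminus\{0\}$, then we set $[x]:=\{s\in T\mid 0\neq s\sqsubseteq x\}$. Two such nodes $x,y$ are {\bf separated} if $[x]\cap[y]=\emptyset$. In this case, list $[x]\cup[y]$ in increasing order, and cut this list into maximal runs contained in $[x]$ or in $[y]$. The {\bf trace} of $\{x,y\}$ is the sequence of the last elements of these runs. Its length is the oscillation of the two branches, and its last two entries are $x$ and $y$, in some order.

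\begin{defi} A {\bf position} is a finite, possibly empty, sequence $(p_1,\ldots,p_l)$ of nodes such that $p_a$ is a $p_{a-1}$-extension of $p_{a-2}$ for $1\leq a\leq l$, where $p_{-1}=p_0:=0$.\end{defi}

The positions of length at least two are exactly the traces of the separated pairs.

We will build finitely many branches by successive moves. Initially, the end of each branch is $0$. A {\bf fresh extension} of a node is an $n$-extension of it, where $n$ is the largest current end. A {\bf move} replaces the end of one branch with a fresh extension of it. The trace of two final ends can then be read from the list of the moves of these two branches. It has one entry for each maximal run of moves of the same branch, namely the node reached at the end of the run.

\begin{defi} A {\bf block subtree} of $T$ is a set $S=\{s_0,s_1,\ldots\}$, with the induced order, such that $s_0=0$ and each $s_{k+1}$ is an $s_k$-extension of one of $s_0,\ldots,s_k$, called its {\bf parent}.\end{defi}

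\begin{lem}\label{block} Let $S$ be a block subtree of $T$. Then $S$ is a tree, and the parent of a node is its immediate predecessor in $S$. If $X\subseteq S$ and $s\in S$, then $\rho_X(s)$ has the same value in $S$ and in $T$. The positions of $S$ are the positions of $T$ with entries in $S$. Two nodes of $S$ are separated in $S$ exactly when they are separated in $T$, and then they have the same trace in both trees. A block subtree of $S$ is a block subtree of $T$.\end{lem}

\pf The sequence $(s_k)$ is increasing. Let $s$ be the parent of $s_{k+1}$. Any $c\in T$ with $s\sqsubset c\sqsubseteq s_{k+1}$ satisfies $s_k<c\leq s_{k+1}$. This gives the first assertion. It also shows that distinct children of $s$ in $S$ lie above distinct children of $s$ in $T$, which gives the assertion about separation. Finally, it shows that if $n,s,t\in S$, then $t$ is an $n$-extension of $s$ in $S$ exactly when it is one in $T$. As $S$ is unbounded in $\omega$, the other assertions follow.\qed

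\section{The epsilon numbers}

In this section, $\varepsilon$ is a countable epsilon number and $m\geq 2$. A subset $X$ of a tree is {\bf large} if $\rho_X(0)\geq\varepsilon$. For instance, $T_\varepsilon$ is large, since $\rho_{T_\varepsilon}=r$.

\medskip

\noindent{\bf Conventions.} We will construct two block subtrees, by the following scheme. Each chosen node $s$ receives an ordinal $\beta_s$, with $\beta_0:=\varepsilon$. A {\bf task} is a pair $(s,\beta)$, where $s$ has been chosen and $\beta<\beta_s$. To treat it at step $k$, we choose an $s_k$-extension $t$ of $s$, and set $s_{k+1}:=t$ and $\beta_t:=\beta$. There are countably many tasks, so we can arrange to treat each of them infinitely often. By induction, the resulting block subtree $S$ satisfies $\rho_S(s)\geq\beta_s$ for each $s\in S$. In particular, $S$ is large.

\subsection{Stabilization}

The equation $\omega^\varepsilon=\varepsilon$ enters through the next lemma.

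\begin{lem}\label{stab} Let $T$ be a large tree, and $f$ be a map from the positions of $T$ into $2$. Then we can find a large block subtree $S$, and a map $g$ from the positions of $S$ into $2$, such that $f(h^\frown t)=g(h)$ for each position $h^\frown t$ of $S$.\end{lem}

\pf We attach to each chosen node $s$ a set $X_s\subseteq T$ with $\rho_{X_s}(s)\geq\omega^{\beta_s}$, starting with $X_0:=T$. By Lemma \ref{rank}, the sets $X$ with $\rho_X(s)<\omega^{\beta_s}$ form an ideal. When $s$ is chosen, we fix an ultrafilter $\mathcal U_s$ on $T$ containing $X_s$ and disjoint from this ideal. For each $n$, the set of $n$-extensions of $s$ is in $\mathcal U_s$, since its complement has rank $0$ at $s$.

Let $h=(p_1,\ldots,p_l)$ be a position whose entries have been chosen. We set $c(h):=p_{l-1}$, which is $0$ if $l\leq 1$. The sequence $h^\frown t$ is a position exactly when $t$ is a $p_l$-extension of $c(h)$. So there is a unique $g(h)\in 2$ such that
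$$Y_h:=\{t\in T\mid h^\frown t\mbox{ is a position and }f(h^\frown t)=g(h)\}\in\mathcal U_{c(h)}.$$

In order to treat the task $(s,\beta)$ at step $k$, let $X$ be the intersection of $X_s$ and of the finitely many sets $Y_h$, where $h$ has entries in $\{s_0,\ldots,s_k\}$ and $c(h)=s$. As $X\in\mathcal U_s$, $\rho_X(s)\geq\omega^{\beta_s}>\omega^\beta$. We choose an $s_k$-extension $t\in X$ of $s$ with $\rho_X(t)\geq\omega^\beta$, and set $X_t:=X$. Note that $S\cap N_t\subseteq X_t$ at the end of the construction.

Now let $h^\frown t'$ be a position of $S$, and $t$ be the child of $c(h)$ in $S$ with $t\sqsubseteq t'$. Then $t$ is larger than the entries of $h$, so it was chosen after them. Thus $t'\in X_t\subseteq Y_h$.\qed

\begin{defi} Let $T$ be a tree, and $G$ be a graph on $T\setminus\{0\}$. An {\bf edge position} is a position of length at least two whose last two entries are adjacent in $G$. We say that $G$ is {\bf $k$-stable} on $T$ if, whenever two positions have the same length $l$ and the same first $\max(l-k,0)$ entries, either both or neither of them is an edge position.\end{defi}

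Stability passes to block subtrees, by Lemma \ref{block}.

\begin{cor}\label{stable} Let $T$ be a large tree, $G$ be a graph on $T\setminus\{0\}$, and $k\in\omega$. Then $G$ is $k$-stable on some large block subtree of $T$.\end{cor}

\pf Let $f_0$ be the characteristic function of the set of edge positions. Applying Lemma \ref{stab} $k$ times, we get a large block subtree $S$ and maps $f_1,\ldots,f_k$ with $f_b(h^\frown t)=f_{b+1}(h)$ for each $b<k$ and each position $h^\frown t$ of $S$.\qed

\subsection{Building cliques}

In this subsection, $T$ is a large tree and $G$ is a graph on $T\setminus\{0\}$ which is $4m$-stable on $T$. We first deal with small oscillations.

\begin{lem}\label{short} If some edge position has length at most $4m$, then $G$ has a clique of size $m$.\end{lem}

\pf Write this length as $l=2k+e$, with $k\geq 1$ and $e\in 2$. By stability, every position of length $l$ is an edge position. We build $m$ branches. We make $k$ rounds of moves in the order $1,\ldots,m$, followed, if $e=1$, by one round in the order $m,\ldots,1$. This is possible: the first move of each branch reaches a node with $\rho_T\geq k$, and each later move lowers this bound by one. Any two of the final ends have a trace of length $l$.\qed

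For large oscillations, we fix a parity $e\in 2$.

\begin{defi} Let $s\in T$ and $X,Y,Z\subseteq T$.

\smallskip

(a) The pair $(s,X)$ is {\bf linked} to $Y$ if there is an edge position $(p_1,\ldots,p_l)$ with $l\equiv e\pmod 2$, $p_1=s$, $p_3,p_5,\ldots\in X$, and $p_2,p_4,\ldots\in Y$.

\smallskip

(b) The pair $(s,X)$ {\bf dominates} $Z$ if $Z$ is large and $(s,X)$ is linked to each large subset of $Z$.

\smallskip

(c) Let $\beta<\varepsilon$. The set $Z$ is {\bf $\beta$-rich} if it is large and the following holds. For each large $Z'\subseteq Z$, each $X\subseteq Z$, and each $t\in X\setminus\{0\}$ with $\rho_X(t)\geq\beta$, there is $s\in X\cap N_t$ such that $(s,X)$ dominates some subset of $Z'$.
\end{defi}

Note that a pair dominating $Z$ dominates each large subset of $Z$.

\begin{lem}\label{bound} Assume that $(s,X)$ dominates $Z$. Then we can find $\delta<\varepsilon$ and $n\in\omega$ such that $(s,X)$ is linked to $Y$ whenever $t$ is an $n$-extension of $0$, $t\in Y\subseteq Z\cap N_t$ and $\rho_Y(t)\geq\delta$.\end{lem}

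\pf Suppose not, and let $(\delta_k)$ be increasing and cofinal in $\varepsilon$. We can find nodes $t_k$ above pairwise distinct children of $0$, and sets $Y_k$ with $t_k\in Y_k\subseteq Z\cap N_{t_k}$ and $\rho_{Y_k}(t_k)\geq\delta_k$, such that $(s,X)$ is linked to no $Y_k$. The set $\bigcup_kY_k$ is large, so $(s,X)$ is linked to it. The entries $p_2,p_4,\ldots$ of a witness lie on one branch, and therefore in one $Y_k$. This is a contradiction.\qed

\begin{lem}\label{dich} Assume that no subset of $T$ is $\beta$-rich, for any $\beta<\varepsilon$. Then some large block subtree of $T$ has no edge position of length congruent to $e$ modulo $2$.\end{lem}

\pf During the construction we keep a large set $R$, initially $T$, which can only decrease. We attach to each chosen node $t\neq 0$ a set $X_t$ containing $t$ such that $\rho_{X_t}(t)\geq\beta_t$ and, for each $s\in X_t\cap N_t$, the pair $(s,X_t)$ dominates no subset of $R$. This last property persists when $R$ decreases.

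In order to treat a task $(0,\beta)$ at step $k$, let $Z$ be the set of $s_k$-extensions of $0$ which are in $R$. It is large, and not $\beta$-rich. Let $Z',X,t$ witness this. We choose $t$, set $X_t:=X$, and replace $R$ with $Z'$.

In order to treat a task $(s,\beta)$ with $s\neq 0$, we choose an $s_k$-extension $t\in X_s$ of $s$ with $\rho_{X_s}(t)\geq\beta$, and set $X_t:=X_s$.

In both cases, $(t,X_t)$ does not dominate $R$. We end the step by replacing $R$ with a large subset $R_t$ to which $(t,X_t)$ is not linked.

Let $(p_1,\ldots,p_l)$ be a position of the resulting tree $S$, with $l\geq 2$. Its entries of odd index are in $X_{p_1}$. Let $t$ be the child of $0$ in $S$ with $t\sqsubseteq p_2$. The entries of even index are in $X_t$. As $t>p_1$, the node $t$ was chosen after $p_1$, and $X_t\subseteq R_{p_1}$. By the choice of $R_{p_1}$, our position is not an edge position with $l\equiv e\pmod 2$.\qed

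We come to the main construction. For each pair of branches, we follow an edge position almost to its end. The work on the other pairs then adds a number of runs which is known in advance, and stability shows that these runs complete an edge.

\begin{lem}\label{clique} Assume that some $Z\subseteq T$ is $\beta$-rich, where $\beta<\varepsilon$. Then $G$ has a clique of size $m$.\end{lem}

\pf By Lemma \ref{short}, we may assume that all edge positions have length larger than $4m$. We set, for $1\leq j\leq m$,
$$\xi_j:=1+(\beta+1)\cdot(m-j)\mbox{,}\qquad b_j:=4(m-j)+1+e.$$
We build $m$ branches in $m$ stages, and $u_i$ denotes the current end of branch $i$. We keep a decreasing large set $R\subseteq Z$, initially $Z$. Stage $j$ starts branch $j$ and defines a set $Z_j\subseteq Z$. At the end of stage $j$, we will have $u_i\in Z_i^{\xi_j}$ for each $i\leq j$. The stage has four steps.

\medskip

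\noindent (1) We do the following for $i=1,\ldots,j-1$ in turn. As $\xi_{j-1}=\xi_j+\beta+1$, the node $u_i$ has a fresh extension $t\in Z_i$ with $\rho_{Z_i}(t)\geq\xi_j+\beta$. We set $X_i:=Z_i^{\xi_j}$. Then $t\in X_i$ and $\rho_{X_i}(t)\geq\beta$, by Lemma \ref{rank}.(c). As $Z$ is $\beta$-rich, there is $v_i\in X_i\cap N_t$ such that $(v_i,X_i)$ dominates a subset of $R$. We replace $R$ with this subset, and move $u_i$ to $v_i$.

\medskip

\noindent (2) Let $Z_j$ be the current value of $R$. It is dominated by $(v_i,X_i)$ for each $i<j$. Let $\delta<\varepsilon$ and $n$ satisfy the conclusion of Lemma \ref{bound} for all these pairs. We set, for $0\leq i<j$,
$$\zeta_i:=\xi_j+1+(\delta+1)\cdot(j-1-i)<\varepsilon.$$
We start branch $j$ by a move to a node $u_j\in Z_j^{\zeta_0}$ which is also an $n$-extension of $0$.

\medskip

\noindent (3) We do the following for $i=1,\ldots,j-1$ in turn, assuming that $u_j\in Z_j^{\zeta_{i-1}}$. As $\zeta_{i-1}=\zeta_i+\delta+1$, the node $u_j$ has a fresh extension $t\in Z_j$ with $\rho_{Z_j}(t)\geq\zeta_i+\delta$. We set $Y:=Z_j^{\zeta_i}\cap N_t$, so that $t\in Y$ and $\rho_Y(t)\geq\delta$. Thus $(v_i,X_i)$ is linked to $Y$. Let $h_{ij}=(p_1,\ldots,p_l)$ be a witness, and $k:=l-b_j$. As $l\equiv e\pmod 2$, $k$ is odd. As $l>4m$ and $b_j\leq 4m-6$, $k\geq 3$.

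We move $u_j$ to $p_2$, then $u_i$ to $p_3$, then $u_j$ to $p_4$, and so on, until $u_i$ reaches $p_k$. These are indeed moves. The first one is a move since $t\sqsubseteq p_2$. The other ones are moves since $u_i$ was equal to $v_i=p_1$ and $h_{ij}$ is a position. Now $u_i\in Z_i^{\xi_j}$, $u_j\in Z_j^{\zeta_i}$, and the trace of $\{u_i,u_j\}$ is $(p_1,\ldots,p_k)$.

\medskip

\noindent (4) As $\zeta_{j-1}=\xi_j+1$, we can move $u_j$ to a node in $Z_j^{\xi_j}$.

\medskip

If $e=1$, then after stage $m$ we move $u_m,\ldots,u_1$ once more, in this order. This is possible since $\xi_m=1$.

Fix $i<j$. Consider the moves of the branches $i$ and $j$ made after $u_i$ reached the entry $p_k$ of $h_{ij}$. The rest of stage $j$ contributes one run of moves of $j$. Each later stage contributes four runs, namely $i,j$ in step (1) and $i,j$ in step (3). If $e=1$, then the last round prolongs the last run of $j$ and adds a run of $i$. So there are exactly $b_j$ runs, and the first one belongs to $j$.

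It follows that the trace of the final pair $\{u_i,u_j\}$ begins with $(p_1,\ldots,p_k)$ and has length $k+b_j$, like $h_{ij}$. As $b_j\leq 4m$, it is an edge position by stability. Thus the final ends form a clique.\qed

\subsection{Proof of Theorem \ref{pos}}

It remains to deal with the pairs which are not separated. We use the topological version, proved in [Ca-Hi], of the Erd\H os-Milner theorem [E-M].

\begin{thm}\label{CH} (Caicedo-Hilton) If $1\leq\beta<\omega_1$ and $1\leq k<\omega$, then
$$\omega^{\omega^{\beta\cdot k}}\to_{\rm top}(\omega^{\omega^\beta},k+1)^2.$$\end{thm}

\noindent{\bf Proof of Theorem \ref{pos}.} Let $G$ be a graph on $\varepsilon=\omega^\varepsilon=T_\varepsilon\setminus\{0\}$ with no clique of size $m$. Corollary \ref{stable} gives a large block subtree on which $G$ is $4m$-stable. We apply Lemmas \ref{clique} and \ref{dich} to this tree with $e=0$, and then to the resulting tree with $e=1$. This gives a large block subtree $S$ of $T_\varepsilon$ with no edge position. By Lemma \ref{block}, two separated nodes of $S$ are never adjacent.

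Let $(\beta_n)$ be an increasing sequence of successor ordinals, cofinal in $\varepsilon$. As $S$ is large and $\omega^{\beta_n\cdot m}<\varepsilon$, we can find children $c_0<c_1<\cdots$ of $0$ in $T_\varepsilon$ such that $S\cap N_{c_n}$ contains a node with $\rho_S\geq\omega^{\beta_n\cdot m}$. By Lemma \ref{type}.(b) and Theorem \ref{CH}, $S\cap N_{c_n}$ contains an independent set homeomorphic to $\omega^{\omega^{\beta_n}}$. As $\beta_n<\omega^{\beta_n}$, this set contains a homeomorphic copy $K_n$ of $\omega^{\beta_n}+1$.

The set $K_n$ is compact. So it is closed, and homeomorphic to its order type. This type is larger than $\omega^{\beta_n}$, since the $\beta_n$-th Cantor-Bendixson derivative of $K_n$ is not empty. The intervals $N_{c_n}$ are increasing and cofinal in $\varepsilon$, so that $\bigcup_nK_n$ is closed and has order type $\varepsilon$. It is independent, since points taken from different sets $K_n$ are separated.\qed

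\section{The other ordinals}

In this section, $\gamma$ is a countable ordinal with $2\leq\gamma<\omega^\gamma$. We set $\theta:=\omega^\gamma$, and work in $T_\theta$.

Let us check that $\omega\cdot\gamma<\theta$. Choose $\delta$ with $\omega^\delta\leq\gamma<\omega^{\delta+1}$, so that $\delta<\gamma$ and $\omega\cdot\gamma<\omega^{1+\delta+1}$. If $\delta$ is infinite, then $1+\delta+1=\delta+1\leq\gamma$. If $\delta$ is finite, then $\delta+2\leq\gamma$ since either $\delta=0$ or $\gamma$ is infinite.

\medskip

\noindent{\bf Notation.} If $0\neq s\sqsubset t$, then $\Delta(s,t)$ is the largest exponent at which the Cantor normal forms of $r(s)$ and $r(t)$ have different coefficients. A {\bf $\lambda$-block} is an interval of ordinals of the form $[\omega^\lambda\cdot\zeta,\omega^\lambda\cdot(\zeta+1))$. Note the following.

\medskip

\noindent ($\Delta1$) $\Delta(s,t)<\lambda$ exactly when $r(s)$ and $r(t)$ are in the same $\lambda$-block.

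\smallskip

\noindent ($\Delta2$) If $s\sqsubseteq s'\sqsubset t'\sqsubseteq t$, then $\Delta(s',t')\leq\Delta(s,t)$.

\smallskip

\noindent ($\Delta3$) For fixed $s$, $\Delta(s,t)$ takes finitely many values, as it is an exponent occurring in $r(s)$.

\medskip

\noindent{\bf Example.} We define a graph $\mathbb G_\gamma$ on $\omega^\theta=T_\theta\setminus\{0\}$. Two nodes are adjacent if they are separated and their trace is a sequence $(p_1,q_1,\ldots,p_8,q_8)$ of length $16$ with
$$\Delta(p_1,p_5)<\Delta(p_5,p_6)\quad\mbox{and}\quad\Delta(q_2,q_3)=\Delta(q_2,q_7).$$

\subsection{Independent sets}

\noindent{\bf Notation.} Let $Y\subseteq T_\theta\setminus\{0\}$, and $B$ be a $\lambda$-block for some $\lambda$. We set $Y_B:=\{s\in Y\mid r(s)\in B\}$. Let $W_B$ be the set of $s\in Y_B$ having, for each $n$, an $n$-extension in $Y\setminus Y_B$.

\begin{lem}\label{ascent} If $\rho_Y(0)\geq\theta$, then we can find $\lambda$, a $\lambda$-block $B$, and $s\in W_B$ with $\rho_{W_B}(s)\geq 4$.\end{lem}

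\pf Suppose not. Then $\rho_{W_B}(s)\leq 4$ for each block $B$ and each $s\in T_\theta$. We prove, by induction on $\lambda$, that $\rho_{Y_B}(s)\leq\omega\cdot\lambda$ if $B$ is a $\lambda$-block and $s\in Y_B$. If $\lambda=0$, then $B$ is a singleton and $Y_B\cap N_s=\{s\}$, so this is clear.

Let $\lambda>0$. We can write $r(s)=\min B+\xi$, with $\xi<\omega^{\lambda'}\cdot k$ for some $\lambda'<\lambda$ and $k\in\omega$. This gives $\lambda'$-blocks $B_1,\ldots,B_k$ such that $Y_B\cap N_s\subseteq Y_{B_1}\cup\cdots\cup Y_{B_k}$. We set
$$V:=\bigcup_{1\leq i\leq k}(Y_{B_i}\setminus W_{B_i}).$$
If $t\in Y_{B_i}\setminus W_{B_i}$, then there is $n$ such that all the $n$-extensions of $t$ in $Y$ are in $Y_{B_i}$. By Lemma \ref{rank}.(a) and the induction hypothesis, $\rho_V(t)\leq\rho_{Y_{B_i}}(t)\leq\omega\cdot\lambda'$. Thus $\rho_V(s)\leq\omega\cdot\lambda'+1$. By Lemma \ref{rank}.(b),
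$$\rho_{Y_B}(s)\leq(\omega\cdot\lambda'+1)\oplus 4k<\omega\cdot\lambda.$$
This completes the induction. For the $\gamma$-block $B=[0,\theta)$ we have $Y_B=Y$. Thus $\rho_Y(0)\leq\omega\cdot\gamma+1<\theta$, which is a contradiction.\qed

\begin{lem}\label{indep} The graph $\mathbb G_\gamma$ has no independent set of order type $\omega^\theta$.\end{lem}

\pf Let $X\subseteq T_\theta\setminus\{0\}$ have order type $\omega^\theta$, and $A:=\{s\mid X\cap N_s\neq\emptyset\}$. By Lemma \ref{type}.(a), $\rho_A(0)\geq\theta$. We set $Y:=\{s\in A\setminus\{0\}\mid\rho_A(s)\geq 2\}$. As $2+\theta=\theta$, $\rho_Y(0)\geq\theta$ by Lemma \ref{rank}. Let $\lambda,B,s$ be given by Lemma \ref{ascent}.

We build two branches by alternating moves $p_1,q_1,\ldots,p_8,q_8$. The following choices for one branch are possible whatever the other branch does.

\medskip

\noindent - We set $p_1:=s$, and choose $p_2,\ldots,p_5\in W_B$ with $\rho_{W_B}(p_a)\geq 5-a$. By definition of $W_B$, we can choose $p_6\in Y\setminus Y_B$. By ($\Delta1$), $\Delta(p_1,p_5)<\lambda\leq\Delta(p_5,p_6)$. We then choose $p_7\in A$ with $\rho_A(p_7)\geq 1$.

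\smallskip

\noindent - As $\theta\geq\omega^2$, we can choose $q_1,q_2\in A$ with $\rho_A(q_1)\geq\omega+1$ and $\rho_A(q_2)\geq\omega$. By ($\Delta3$) and Lemma \ref{rank}, there is $V\subseteq A\cap N_{q_2}\setminus\{q_2\}$ on which $\Delta(q_2,\cdot)$ is constant and such that $\rho_V(q_2)\geq\omega$. We choose $q_3,\ldots,q_7\in V$ with $\rho_V(q_a)\geq 8-a$.

\medskip

Finally, $p_7$ and $q_7$ have $n$-extensions in $A$, and therefore in $X$, for each $n$. So we can choose $p_8,q_8\in X$. These two points are adjacent in $\mathbb G_\gamma$.\qed

\subsection{Cliques}

We use the following weak form of the bounds in [Da-S] and [Sz]. An {\bf alternation} in a sequence is a subsequence $a,b,a,b,\ldots$ with $a\neq b$.

\begin{thm}\label{DS} (Davenport-Schinzel) Fix $l\in\omega$. The maximal length of a sequence on $N$ symbols, with no two equal consecutive terms and no alternation of length $l$, is $o(N^2)$ as $N\to\infty$.\end{thm}

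We fix $N\geq 3$ such that this maximal length is less than $\binom N2$ when $l=17$. By Ramsey's theorem, there is $m_0$ such that any coloring with $16$ colors of the triples from a set of size $m_0$ is constant on the triples from some subset of size $N$. Note that $m_0$ does not depend on $\gamma$.

\begin{lem}\label{nocl} The graph $\mathbb G_\gamma$ has no clique of size $m_0$.\end{lem}

\pf Suppose that $x_1,\ldots,x_{m_0}$ form a clique, numbered so that $\min[x_i]$ increases with $i$. For $i<j$, let $(p^{ij}_1,q^{ij}_1,\ldots,p^{ij}_8,q^{ij}_8)$ be the trace of $\{x_i,x_j\}$. It is increasing, $p^{ij}_a\in[x_i]$, and $q^{ij}_a\in[x_j]$.

\medskip

\noindent{\bf Claim.} {\it If $i<j<k$, then there is $a$ such that $p^{ij}_a\neq p^{ik}_a$ or $q^{ik}_a\neq q^{jk}_a$.}

\medskip

Suppose not. We set $P_a:=p^{jk}_a$ and $Q_a:=q^{ij}_a$, which are nodes in $[x_j]$. Whenever the indices make sense,
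$$P_a<q^{jk}_a=q^{ik}_a<p^{ik}_{a+1}=p^{ij}_{a+1}<Q_{a+1}\mbox{,}$$
$$Q_a<p^{ij}_{a+1}=p^{ik}_{a+1}<q^{ik}_{a+1}=q^{jk}_{a+1}<P_{a+2}.$$
As $[x_j]$ is a chain, $P_1\sqsubset Q_2\sqsubset Q_3\sqsubset P_5\sqsubset P_6\sqsubset Q_7$. Using ($\Delta2$) and the adjacency of $x_i$ and $x_j$, we get
$$\Delta(P_5,P_6)\leq\Delta(Q_2,Q_7)=\Delta(Q_2,Q_3)\leq\Delta(P_1,P_5).$$
This contradicts the adjacency of $x_j$ and $x_k$.\hfill$\diamond$

\medskip

We color each triple with one of the $16$ inequalities of the claim that it satisfies. Let $I$ be a homogeneous set of size $N$. If its color is $p^{ij}_a\neq p^{ik}_a$, then the nodes $p^{ij}_a$, for $i<j$ in $I$, are pairwise distinct, since the sets $[x_i]$ are pairwise disjoint. In the other case, the same holds for the nodes $q^{ij}_a$. So the traces of the pairs from $\{x_i\mid i\in I\}$ have at least $\binom N2$ distinct entries.

List $\bigcup_{i\in I}[x_i]$ in increasing order, cut the list into maximal runs contained in one $[x_i]$, and replace each run with the corresponding $i$. Any entry of one of our traces is the last element of a run. So the resulting sequence has length at least $\binom N2$. It has no two equal consecutive terms. It has no alternation of length $17$, since the traces have length $16$. This contradicts the choice of $N$.\qed

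\noindent{\bf Proof of Theorem \ref{neg}.} The graph $\mathbb G_\gamma$ is a witness, by Lemmas \ref{indep} and \ref{nocl}.\qed

\noindent{\bf Proof of Theorem \ref{main}.} Let $m_0$ be as in Theorem \ref{neg}. The implication (a) $\Rightarrow$ (b) is trivial. The implication (c) $\Rightarrow$ (a) follows from Ramsey's theorem for $\omega$, from [Sp] for $\omega^2$, from [La1] for $\omega^\omega$, and from Theorem \ref{pos} for the epsilon numbers.

Assume (b), so that $\alpha\to(\alpha,3)^2$. Then $\alpha$ is indecomposable. Otherwise it is the union of two intervals of smaller order types, and the complete bipartite graph between them is a counterexample. Thus $\alpha=\omega^\theta$ for some $\theta\geq 1$, and we may assume that $\theta\geq 3$. By [G-La], $\omega^\theta\not\to(\omega^\theta,3)^2$ if $\theta\geq 3$ is countable and decomposable. So $\theta=\omega^\gamma$ for some $\gamma\geq 1$. By Theorem \ref{neg}, either $\gamma=1$ or $\gamma=\omega^\gamma$. In the first case $\alpha=\omega^\omega$. In the second case $\alpha=\gamma$ is an epsilon number.\qed

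\section{References}

\noindent [B]\ \ J. E. Baumgartner, Partition relations for countable topological spaces, {\it J. Combin. Theory Ser. A} 43 (1986), 178-195

\noindent [Ca-Hi]\ \ A. E. Caicedo and J. Hilton, Topological Ramsey numbers and countable ordinals, {\it Foundations of mathematics, Contemp. Math.} 690 (2017), 87-120

\noindent [C]\ \ C. C. Chang, A partition theorem for the complete graph on $\omega^\omega$, {\it J. Combin. Theory Ser. A} 12 (1972), 396-452

\noindent [D]\ \ C. Darby, Negative partition relations for ordinals $\omega^{\omega^\alpha}$, {\it J. Combin. Theory Ser. B} 76 (1999), 205-222

\noindent [Da-S]\ \ H. Davenport and A. Schinzel, A combinatorial problem connected with differential equations, {\it Amer. J. Math.} 87 (1965), 684-694

\noindent [E]\ \ P. Erd\H os, Some problems on finite and infinite graphs, {\it Logic and combinatorics, Contemp. Math.} 65 (1987), 223-228

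\noindent [E-M]\ \ P. Erd\H os and E. C. Milner, A theorem in the partition calculus, {\it Canad. Math. Bull.} 15 (1972), 501-505

\noindent [G-La]\ \ F. Galvin and J. A. Larson, Pinning countable ordinals, {\it Fund. Math.} 82 (1974/75), 357-361

\noindent [H-La]\ \ A. Hajnal and J. A. Larson, Partition relations, {\it Handbook of set theory}, Springer, 2010, 129-213

\noindent [K-So]\ \ J. Ketonen and R. Solovay, Rapidly growing Ramsey functions, {\it Ann. of Math.} 113 (1981), 267-314

\noindent [La1]\ \ J. A. Larson, A short proof of a partition theorem for the ordinal $\omega^\omega$, {\it Ann. Math. Logic} 6 (1973), 129-145

\noindent [La2]\ \ J. A. Larson, An ordinal partition avoiding pentagons, {\it J. Symbolic Logic} 65 (2000), 969-978

\noindent [L]\ \ D. Lecomte, On small analytic relations, {\it arXiv preprint} (2020)

\noindent [Sc]\ \ R. Schipperus, Countable partition ordinals, {\it Ann. Pure Appl. Logic} 161 (2010), 1195-1215

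\noindent [Sp]\ \ E. Specker, Teilmengen von Mengen mit Relationen, {\it Comment. Math. Helv.} 31 (1957), 302-314

\noindent [Sz]\ \ E. Szemer\'edi, On a problem of Davenport and Schinzel, {\it Acta Arith.} 25 (1974), 213-224

\noindent [T]\ \ S. Todor\v cevi\'c, {\it Introduction to Ramsey spaces}, Annals of Mathematics Studies 174, Princeton University Press, 2010

\end{document}
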